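\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{refTheorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\CP{{\mathbb{CP}}}
\def\cO{{\mathcal O}}
\def\ft{{\mathfrak t}}
\def\inv{^{-1}}
\def\eps{\epsilon}
\def\ssminus{\smallsetminus}
\def\Bl{\operatorname{Bl}}
\def\GL{\operatorname{GL}}

\begin{document}

\title[Birational classification of torus actions]
{Birational classification of Hamiltonian torus actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

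\begin{abstract}
We classify Hamiltonian torus actions on compact symplectic manifolds, in
every dimension and every complexity, up to equivariant blow-ups, blow-downs
and deformations. The only invariant is the birational class of the reduced
space. The main step is a symplectic weak factorization theorem, which removes
the semifree hypothesis from the theorem of Guillemin and Sternberg on the
variation of reduced spaces.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $T$ be a torus of dimension $d \geq 1$, with weight lattice
$\ell^* \subset \ft^*$. In this paper a \textbf{Hamiltonian $T$-manifold} is a
compact connected symplectic manifold $(M,\omega)$ with a faithful symplectic
action of $T$ that has a moment map $\Phi \colon M \to \ft^*$. Its
\textbf{complexity} is $k = \frac12 \dim M - d$. A \textbf{vertex component}
is the preimage of a vertex of the polytope $\Phi(M)$. Equivalently, it is a
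component of the fixed point set whose non-zero isotropy weights lie in an open
half-space.

Two compact symplectic manifolds with symplectic actions of a compact Lie group
$G$ are \textbf{deformation equivalent} if there is an equivariant
diffeomorphism between them under which their forms are joined by a path of
invariant symplectic forms. They are \textbf{equivariantly birational} if they
are related by a finite sequence of deformation equivalences, and of symplectic
blow-ups and blow-downs along invariant symplectic submanifolds. We stress that
all the centers and all the intermediate spaces are smooth manifolds. When $G$
is trivial we say \textbf{birational}; this is the relation that was studied by
Guillemin and Sternberg \cite{GS} and by Hu, Li and Ruan \cite{HLR}.

Up to isomorphism, Hamiltonian $T$-manifolds of complexity zero were classified
by Delzant \cite{De}. In complexity one, Karshon \cite{Ka} settled dimension
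four. Karshon and Tolman \cite{KT1,KT2,KT3} classified, in all dimensions, the
\emph{tall} spaces, those in which no reduced space is a point; for recent work
on other spaces see \cite{Liu}. As they observe in \cite{KT2}, a classification
in complexity two would contain a classification of symplectic four-manifolds.
Thus, in complexity $k$, the most that one can ask for is a reduction to
non-equivariant symplectic geometry in dimension $2k$. In this paper we obtain
such a reduction for every $k$, with birational equivalence in place of
isomorphism.

For holomorphic actions on projective manifolds, the corresponding statements
follow from the Bia{\l}ynicki-Birula decomposition \cite{BB} and the weak
factorization theorem \cite{AKMW,Wl2}. These arguments do not apply here: many
Hamiltonian $T$-manifolds have no invariant K\"ahler structure \cite{To,CKT},
and a symplectic manifold has no ideal sheaves to blow up. In the symplectic
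category, Guillemin and Sternberg \cite{GS} showed that the reduced spaces of a
\emph{semifree} circle action are birational. For other actions the reduced
spaces are orbifolds, which are related by weighted blow-ups \cite{Go}.
Niederkr\"uger and Pasquotto \cite{NP} resolved the singularities of one such
orbifold at a time. For four dimensional reduced spaces, see also \cite{LP}.
What was missing is a way to compare the resolutions on the two sides of a
critical value by means of smooth blow-ups.

We state three theorems. The first two are deduced from the third.

\subsection*{Ruled and rational manifolds}

Our first theorem says that a Hamiltonian $T$-manifold is determined
birationally by any one of its vertex components.

\begin{Theorem} \label{thm:ruled}
Let $F$ be a vertex component of a Hamiltonian $T$-manifold $M$, and let
$\alpha_1,\dots,\alpha_r$ be the weights on its normal bundle. Then $M$ is
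equivariantly birational to $F \times \CP^r$, where $T$ acts trivially on $F$
and acts on $\CP^r$ with weights $0,\alpha_1,\dots,\alpha_r$.
\end{Theorem}

\begin{Corollary}
A compact connected symplectic $2n$-manifold with a non-trivial Hamiltonian
circle action is birational to $F \times \CP^r$, where $F$ is the minimum of
the moment map and $r \geq 1$. If the minimum is a point, in particular if the
fixed points are isolated, the manifold is birational to $\CP^n$.
\end{Corollary}

Uniruledness is a birational invariant \cite{HLR}, so this strengthens McDuff's
theorem that Hamiltonian circle manifolds are uniruled \cite{Mc2}. Rationality
is a real restriction even for uniruled manifolds; see Cai's theorem on the
quartic threefold \cite{Cai}.

\subsection*{The classification theorem}

Fix a basis of $\ell^*$, and use it to let $T$ act on $(S^2)^d$ by rotating the
factors.

\begin{Theorem}[Classification] \label{thm:classification}
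Let $M$ be a Hamiltonian $T$-manifold of complexity $k$.
\begin{enumerate}
\item There is a compact connected symplectic $2k$-manifold $B$ such that $M$
is equivariantly birational to $B \times (S^2)^d$, with $T$ acting trivially
on $B$.
\item Two Hamiltonian $T$-manifolds are equivariantly birational if and only
if the corresponding manifolds $B$ are birational.
\item One can take $B = F \times (S^2)^{k-f}$ for any vertex component $F$,
where $2f = \dim F$. One can also take $B = \Phi\inv(\alpha)/T$ for any
non-empty moment fiber on which $T$ acts freely.
\end{enumerate}
\end{Theorem}

Every $B$ occurs, so the equivariant birational classes in complexity $k$ are
in bijection with the birational classes of compact connected symplectic
$2k$-manifolds.

\begin{Example}
In complexity zero, $B$ is a point. So any two symplectic toric $T$-manifolds
are equivariantly birational. This is the theorem of Morelli \cite{Mo} and
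W{\l}odarczyk \cite{Wl1}, for Delzant polytopes. We do not use their theorem.
\end{Example}

\begin{Example}
In complexity one, $B$ is a surface. So the genus is the only birational
invariant, whether or not the space is tall. The skeleton, the
Duistermaat--Heckman measure and the painting of \cite{KT2,KT3} can all be
undone by blowing up, blowing down and deforming. For instance, Tolman's
non-K\"ahler six-manifold \cite{To} is equivariantly birational to $\CP^3$
with a linear action.
\end{Example}

\begin{Example}
In complexity two, $B$ is a symplectic four-manifold, which we may take to be
minimal \cite{Mc1}. Thus every faithful Hamiltonian circle action on a compact
connected six-manifold is equivariantly birational to the rotation of
$B \times S^2$ for a minimal $B$. If the minimum and the maximum are both four
dimensional, they are birational to each other.
\end{Example}

\subsection*{The factorization theorem}

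Both results rest on the following symplectic analogue of weak factorization.

\begin{Theorem}[Factorization] \label{thm:factorization}
Let the circle act on a connected symplectic manifold $W$ with a moment map $H$
that is proper as a map to an open interval. Let a compact Lie group $G$ act
symplectically on $W$, commuting with the circle and preserving $H$. If the
circle acts freely on two non-empty level sets $H\inv(h)$ and $H\inv(h')$, then
the reduced spaces $H\inv(h)/S^1$ and $H\inv(h')/S^1$ are $G$-equivariantly
birational.
\end{Theorem}

Nothing is assumed about the stabilizers between the two level sets. In
particular, the word ``semifree'' can be dropped from the definition of
birational cobordism in \cite{HLR}. For level sets on which the action is not
free, see Theorem~\ref{orbifold version}.

The plan of desingularizing a cobordism through its quotients comes from Morelli
and W{\l}odarczyk \cite{Mo,Wl2}. We carry it out by a descending induction on
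the largest order $q$ of a finite stabilizer. The surgery of \cite{NP} removes
the points with stabilizer $\Z_q$ from a regular level set. We show that it is
compatible with crossing a critical value and with blowing up, modulo moves that
only involve smaller stabilizers. The key observation is that, because $q$ is
maximal, the auxiliary circle action in this surgery remains semifree at the
fixed points.

Section~\ref{sec:background} collects facts about cuts and blow-ups.
Sections~\ref{sec:resolve} through~\ref{sec:proof factorization} form Part~I
and lead to Theorem~\ref{thm:factorization}. We define the surgery in
Section~\ref{sec:resolve} and prove the two compatibility statements in
Sections~\ref{sec:crossing} and~\ref{sec:blowing}. Part~II contains the
classification. In Section~\ref{sec:vertex} we replace a Hamiltonian
$T$-manifold by a projective bundle over a vertex component, in
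Section~\ref{sec:bundles} we trivialize this bundle, and in
Section~\ref{sec:proof} we prove Theorems~\ref{thm:ruled}
and~\ref{thm:classification}.

\section{Basic properties of cuts and blow-ups}
\label{sec:background}

In this section we set up the objects on which the induction runs, and we adapt
some standard constructions to them.

Let $K = S^1$, and let $G$ be a compact Lie group. Unless we say otherwise,
``invariant'' refers to all the given actions, while ``stabilizer'', ``weight''
and ``fixed point'' refer to $K$. We scale the symplectic form on $\C$ so that
the circle action of weight one has moment map $|w|^2$.

\subsection*{Levels and cobordisms}

\begin{Definition}
A \textbf{level} is a compact manifold $P$ with an action of $K \times G$ and an
invariant closed two-form $\omega$, such that $K$ acts with finite stabilizers
and faithfully on each component, and the kernel of $\omega$ is the tangent line
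to the $K$-orbits. The \textbf{order} of $P$ is the largest order of a
stabilizer. Deformation equivalence is defined as for symplectic manifolds,
using paths of such two-forms.
\end{Definition}

A level of order one is an equivariant principal circle bundle over a compact
symplectic $G$-manifold.

\begin{Definition}
A \textbf{cobordism} is a symplectic manifold $W$ with a symplectic action of
$K \times G$ and an invariant moment map $H \colon W \to I$ for $K$, such that
$I$ is an open interval, $H$ is proper, $K$ acts faithfully on each component,
and both positive and negative weights occur at every fixed point. It has
\textbf{order at most $q$} if every finite stabilizer has order at most $q$.
\end{Definition}

In a cobordism of order at most $q$, all the weights lie in $[-q,q]$. If $h$ is
a regular value then $H\inv(h)$ is a level, and its deformation class is
constant as $h$ runs through an interval of regular values. Conversely, let
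$\theta$ be an invariant connection one-form for the $K$-action on a level $P$.
For small $\eps$, the \textbf{thickening} $P \times (-\eps,\eps)$, with the form
$\omega + d(H\theta)$, is a cobordism without fixed points. Here $H$ is the
second coordinate.

\subsection*{Cuts}

Let $X$ be a symplectic manifold or a level. Let a circle $\sigma$ act on an
invariant open subset $U$, preserving $\omega$ and commuting with the given
actions, with an invariant moment map $\psi$. Let $c$ be a regular value of
$\psi$ such that $\{\psi \leq c\}$ is closed in $X$ and $\sigma$ acts freely on
$\psi\inv(c)$. Following Lerman \cite{Le}, the \textbf{cut} of $X$ at
$\psi \geq c$ is the union of $X \ssminus \{\psi \leq c\}$ with the reduced
space
\begin{equation} \label{cut}
\big\{ (x,w) \in U \times \C \ \big| \ \psi(x) - |w|^2 = c \big\} / \sigma .
\end{equation}
Here $\sigma$ acts on $\C$ with weight $-1$, the other groups act trivially on
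$\C$, and the gluing map is $x \mapsto [x,\sqrt{\psi(x)-c}\,]$. We call the
subset $\psi\inv(c)/\sigma$, where $w=0$, the \textbf{new divisor}.

On a level, the critical points of $\psi$ are the points with infinite
stabilizer in $K \times \sigma$. Hence the cut of a level is a level. In a
cobordism, $\sigma$ preserves $H$, so cutting commutes with passing to a regular
level. Compact cuts whose data vary smoothly with a parameter in a connected
manifold are deformation equivalent, by the equivariant version of Ehresmann's
theorem.

\subsection*{Rotations and blow-ups}

A \textbf{center} in $X$ is a closed invariant submanifold $C$, with components
of positive codimension, such that $\omega$ and its restriction to $C$ have the
same kernel along $C$. Its normal bundle $\nu$ is an equivariant symplectic
vector bundle. Choose an invariant compatible complex structure on $\nu$. By the
equivariant symplectic neighbourhood theorem, for every invariant orthogonal
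splitting of $\nu$, the torus that rotates the summands acts on a neighbourhood
of $C$, preserving $\omega$ and commuting with the given actions. (If $X$ is a
level, apply the theorem to a thickening.)

A \textbf{rotation} about $C$ is a circle action $\rho$ near $C$ that fixes $C$,
preserves $\omega$, commutes with the given actions, and acts on $\nu$ with
positive weights for some invariant compatible complex structure. Its moment
map $\mu$, normalized to vanish on $C$, is positive off $C$. We use two kinds of
rotation, both of which exist by the previous paragraph.
\begin{itemize}
\item The rotation is \textbf{ordinary} if all its weights are $1$.
\item Let $C$ be a union of components of the fixed set of $\Z_q \subset K$,
where $q \geq 2$. Write $\nu = \bigoplus_{0<a<q} \nu_a$, where $\zeta \in \Z_q$
acts on $\nu_a$ by $\zeta^a$. The rotation has \textbf{type $q$} if its weight
on $\nu_a$ is $q-a$.
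\end{itemize}

The \textbf{blow-up} $\Bl_C X$ is the cut at $\mu \geq \delta$ for an ordinary
rotation and a small $\delta > 0$. Its new divisor is $\PP(\nu)$. This maps
equivariantly to $C$, so blowing up does not increase the order of a level.

Suppose that a torus acts on a symplectic manifold $X$ and fixes $x \in C$, with
weights $\gamma_i$ on $T_xC$ and $\beta_1,\dots,\beta_s$ on $\nu_x$. The fixed
points of $\Bl_C X$ over $x$ are the lines that lie in weight spaces of $\nu_x$.
At a line of weight $\beta_1$, the weights are
\begin{equation} \label{blowup weights}
\gamma_i, \qquad \beta_1, \qquad \beta_2 - \beta_1, \ \dots, \ \beta_s - \beta_1 .
\end{equation}

\begin{Lemma} \label{choices}
Let $(X,\omega)$ be a level or a compact symplectic $G$-manifold, and let $C$ be
a center.
\begin{enumerate}
\item Let $\omega_t$ be a deformation in which $C$ remains a center, and let
$\rho_0$ and $\rho_1$ be rotations of the same kind for $\omega_0$ and
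$\omega_1$. Then there is such a deformation $\omega_t'$, with the same
endpoints, and a smooth family of rotations of this kind for $\omega_t'$ that
joins $\rho_0$ to $\rho_1$ near $C$.
\item Suppose that $X$ is a level and $C = X^{\Z_q}$, and let $C'$ be another
center. After a deformation in which $C'$ remains a center, there is a rotation
of type $q$ about $C$ that preserves $C'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose an invariant metric $g$, an invariant complement $\nu'$ to $\ker\omega$
in $(TC)^\omega$, and an invariant compatible complex structure $J$ on
$\nu' \cong \nu$. Use the exponential map on $\nu'$ to transport the linear
circle action of the given kind to an action $\rho$ near $C$. The average
$\bar\omega$ of $\omega$ under $\rho$ agrees with $\omega$ at the points of $C$.
The radial homotopy operator gives $\bar\omega - \omega = d\beta$, where $\beta$
is invariant and vanishes to second order along $C$. On a level, $\beta$ is also
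$K$-basic.

Let $\chi_\eps(v) = \chi(|v|/\eps)$, where $\chi$ is a cut-off function that
equals $1$ near $0$. Then $d(\chi_\eps\beta) = O(\eps)$. So for small $\eps$ the
forms $\omega + s\, d(\chi_\eps\beta)$, for $0 \leq s \leq 1$, are a deformation
in which any given center remains a center. For the last of these forms, $\rho$
is a rotation.

To prove (1), note that $\rho_0$ and $\rho_1$ arise in this way, with $\beta=0$:
take metrics that are invariant under them near $C$, and let $\nu'$ be the sum
of their non-trivial weight spaces. The choices $(g,\nu',J)$ can be
interpolated, so we can apply the construction with the parameter $t$.

To prove (2), choose $g$ so that $C'$ is totally geodesic, and let $\nu'$ be the
sum of the non-trivial isotypic components for $\Z_q$. Over $C \cap C'$, the
intersection $\nu' \cap TC'$ is an invariant symplectic subbundle; choose $J$ to
preserve it. The linear action preserves this subbundle, and the exponential map
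takes it onto a neighbourhood of $C \cap C'$ in $C'$.
\end{proof}

In particular, the deformation class of $\Bl_C X$ depends only on the
deformation class of the pair $(X,C)$.

\subsection*{Semifree flips}

The next lemma is due to Guillemin and Sternberg \cite{GS}. We need it for
levels as well, so we include a proof.

\begin{Lemma} \label{flip}
Let $X$ be a symplectic manifold or a possibly non-compact level. Let a circle
$\sigma$ act semifreely on $X$, preserving $\omega$ and commuting with the given
actions, with an invariant moment map $\psi$. Assume that its fixed set $Y$ is
compact, that $\psi|_Y = 0$, and that both of the weights $\pm 1$ of $\sigma$
occur on each component of $Y$. Let $X_c$, for $c$ near $0$, be a proper family
of spaces that agrees with $\psi\inv(c)/\sigma$ near $Y$ and is a smooth family
of symplectic manifolds, or of levels, away from $Y$. Then, for small $c>0$, the
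spaces $X_c$ and $X_{-c}$ have deformation equivalent blow-ups.
\end{Lemma}

\begin{proof}
Split the normal bundle of $Y$ as $N^+ \oplus N^-$ by the weights of $\sigma$.
Near $Y$, let $\tau_\pm$ be the circle action that rotates $N^\pm$ with weight
one, and let $\psi_\pm \geq 0$ be its moment map. Then
$\sigma = \tau_+\tau_-\inv$ and $\psi = \psi_+ - \psi_-$.

For small $a_+,a_- > 0$, let $X(a_+,a_-)$ be the cut of $X_{a_+-a_-}$ at
$\psi_+ \geq a_+$, or equivalently at $\psi_- \geq a_-$. Near $Y$ it is the
quotient of
$$ \big\{ (x,w) \ \big| \ \psi_+(x) = a_+ + |w|^2, \
   \psi_-(x) = a_- + |w|^2 \big\} $$
by the torus $\tau_+ \times \tau_-$, where both factors act on $w$ with weight
$-1$. This torus acts freely, because $\psi_+$ and $\psi_-$ are positive. In the
case of a level, $K$ acts locally freely on the quotient, because it does so on
$Y$. Hence the spaces $X(a_+,a_-)$ form a smooth family, including where
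$a_+ = a_-$, and they are all deformation equivalent.

For $c>0$, the circle $\tau_-$ induces an ordinary rotation of $X_c$ about the
center $\{\psi_- = 0\} = \PP(N^+)$. So $X(c+\delta,\delta)$ is a blow-up of
$X_c$ for small $\delta$. In the same way, $X(\delta,c+\delta)$ is a blow-up of
$X_{-c}$.
\end{proof}

\section*{Part I: Factorization}

\section{Resolving a level}
\label{sec:resolve}

In this section we describe the surgery of Niederkr\"uger and Pasquotto
\cite{NP}, which lowers the order of a level, and we formulate the inductive
step.

Fix $q \geq 2$, and let $P$ be a level of order at most $q$. Then
$Z = P^{\Z_q}$ is a center, and the stabilizer of each of its points is exactly
$\Z_q$. Let $\rho$ be a rotation of type $q$ about $Z$, with moment map $\mu$.
For $\zeta \in \Z_q$, the composition $K(\zeta)\rho(\zeta)$ fixes $Z$ and acts
trivially on its normal bundle, so it is the identity near $Z$. Hence the
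formula
\begin{equation} \label{sigma}
\sigma(t^q) = K(t)\,\rho(t)
\end{equation}
defines a circle action $\sigma$ near $Z$, with moment map $\mu/q$. On $Z$ this
is the action of $K/\Z_q$, which is free. So $\sigma$ is free near $Z$.

\begin{Definition}
The level $R_qP$ is the cut of $P$ by $\sigma$ at $\mu \geq \delta$, for a small
$\delta > 0$. If $Z$ is empty, then $R_qP = P$.
\end{Definition}

\begin{Lemma} \label{order drops}
The level $R_qP$ has order at most $q-1$. Its deformation class depends only on
the deformation class of $P$.
\end{Lemma}

\begin{proof}
The second claim follows from Lemma~\ref{choices}(1). A point off the new
divisor is a point of $P \ssminus Z$, so its stabilizer has order less than $q$.

Identify a neighbourhood of $Z$ with a disc bundle in $\nu$, equivariantly for
$K$ and $\rho$. A point of the new divisor is the $\sigma$-orbit of a non-zero
vector $v \in \nu_z$. By \eqref{sigma}, if $t \in K$ fixes this orbit then
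$\rho(t)v = \sigma(s)v$ for some $s$. Projecting to $Z$, where $\sigma$ is free,
we get $s=1$. So $t^{q-a} = 1$ for each $a$ such that $v$ has a non-zero
component in $\nu_a$.
\end{proof}

\begin{Definition} \label{relation}
For $q \geq 1$, let $\sim_q$ be the equivalence relation on levels of order at
most $q$ that is generated by the following moves.
\begin{enumerate}
\item[(D)] Deformation equivalent levels are related.
\item[(C)] Any two regular levels of a cobordism of order at most $q$ are
related.
\item[(B)] A level of order at most $q$ is related to its blow-ups.
\end{enumerate}
\end{Definition}

Our aim is to show that $P \sim_q P'$ implies $R_qP \sim_{q-1} R_qP'$. For (D)
this is Lemma~\ref{order drops}. The next two sections treat (C) and (B).

\section{Crossing a critical value}
\label{sec:crossing}

This section contains the main step of the proof.

\begin{Proposition} \label{crossing}
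Let $q \geq 2$. If $P$ and $P'$ are regular levels of a cobordism $W$ of order
at most $q$, then $R_qP \sim_{q-1} R_qP'$.
\end{Proposition}

By Lemma~\ref{order drops}, we may assume that $0$ is the only critical value of
$H$, and it is enough to compare $H\inv(h)$ with $H\inv(-h)$ for one small
$h > 0$.

Let $Z$ be the union of those components of $W^{\Z_q}$ on which $K$ acts
non-trivially. It is a center, and it contains every point whose stabilizer has
order $q$. Let $\rho$ be a rotation of type $q$ about $Z$, with moment map
$\mu$. Identify a neighbourhood of $Z$ with a disc bundle in its normal bundle
$\nu$, equivariantly for $K$ and $\rho$. As before, \eqref{sigma} defines a
circle action $\sigma$ on this neighbourhood. Its moment map is $m/q$, where
$$ m = H + \mu . $$
Since $H$ is proper, after replacing $I$ by a small interval $(-b,b)$ we may
assume that $\rho$ is defined on a set $U = \{\mu < 3b\}$, and that
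$\{\mu \leq 2b\}$ is closed in $W$.

Over the fixed set $Z^K$, let $\nu^j$ be the subbundle of $\nu$ on which $K$
acts with weight $j$, and let $\nu^- = \bigoplus_{j<0}\nu^j$. All weights lie in
$[-q,q]$, and those that are divisible by $q$ are tangent to $Z$. So the weights
of the three circles at a point of $Z^K$ are as follows, where $0<j<q$:
\begin{equation} \label{table}
\begin{array}{c|ccc}
 & K & \rho & \sigma \\ \hline
TZ & 0,\ q,\ -q & 0 & 0,\ 1,\ -1 \\
\nu^{j} & j & q-j & 1 \\
\nu^{-j} & -j & j & 0
\end{array}
\end{equation}

\begin{Lemma} \label{local structure}
In this situation the following hold on $U$.
\begin{enumerate}
\item The action of $\sigma$ is semifree. Its fixed set is $\nu^-$, and $m=0$
there.
\item On $\nu^j$, for $j>0$, we have $(q-j)H = j\mu$. Thus $H = jm/q$, and
$H>0$ off the zero section.
\item Suppose that $v$ lies neither in $Z$, nor in $\nu^-$, nor in $\nu^j$ for
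any $j>0$. Then the stabilizer in $K$ of the $\sigma$-orbit of $v$ has order
less than $q$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $z \in Z$ is not a fixed point, its stabilizer is $\Z_q$, so $\sigma$ acts
freely at $z$ and at all the points over $z$. Over $Z^K$, the last column of
\eqref{table} shows that $\sigma$ is semifree with fixed set $\nu^-$. A moment
map is locally constant on the fixed set of its circle, and $H = \mu = 0$ on
$Z^K$. This proves (1). Applying the same fact to the circle
$K(t^{q-j})\rho(t^{-j})$, which fixes $\nu^j$, we get (2).

For (3), let $v \in \nu_z$, and let $t \in K$ fix its $\sigma$-orbit. If
$z \notin Z^K$, we argue as in Lemma~\ref{order drops}. If $z \in Z^K$, write
$K(t)v = \sigma(s)v$. If $v$ has a non-zero component in some $\nu^{-j}$ with
$j>0$, then $t^j = 1$. Otherwise $v$ has non-zero components in $\nu^j$ and
$\nu^{j'}$ with $0 < j' < j < q$. Then $t^j = s = t^{j'}$, so $t^{j-j'} = 1$.
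\end{proof}

\begin{proof}[Proof of Proposition~\ref{crossing}]
For $0 < |c| < b$, let $W_c$ be the cut of $W$ by $\sigma$ at $m \geq c$. It is
a symplectic manifold by Lemma~\ref{local structure}(1), and $H$ induces a
proper moment map on it. Let $P(h,c)$ be the set where $H=h$ in $W_c$. For
$h \neq 0$, this is the cut of $H\inv(h)$ at $\mu \geq c-h$. Hence, for
$0 < \delta \ll h \ll b$,
$$ P(h,h+\delta) = R_q\big(H\inv(h)\big) \quad \text{and} \quad
   P(-h,-h+\delta) = R_q\big(H\inv(-h)\big). $$
We will join these two levels through $P(-h,h+\delta)$, varying first the value
of $H$ and then $c$.

Consider the part of $W_c$ where $H<c$. On $Z$ we have $m = H$, so the cut has
removed all the points of $Z$ from this part. Therefore the finite stabilizers
off the new divisor have order less than $q$. On the new divisor we apply
Lemma~\ref{local structure}, and we conclude:
\begin{equation} \label{claim}
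\begin{minipage}{4.3in}
Where $H<c$, every finite stabilizer in $W_c$ has order less than $q$. The fixed
points on the new divisor are the $\sigma$-orbits in $\nu^j$ for $0<j<q$, and at
these points $H = jc/q > 0$.
\end{minipage}
\end{equation}

\smallskip
\noindent\textbf{Step 1.}
Let $c = h+\delta$. We check that the part of $W_c$ where $H<c$ is a cobordism.
Fixed points off the new divisor are fixed points of $W$, with the same weights.
At a fixed point that comes from $v \in \nu^j_z$, the weights are computed by
letting $K(t)\sigma(t^{-j})$ act on $U \times \C$ in \eqref{cut}. The weight on
$\C$ is $j>0$. Moreover, $K$ has a negative weight at $z$. By \eqref{table}, if
this weight is $-q$ then it gives the weight $j-q<0$, and otherwise it is
unchanged. So both signs occur.

By \eqref{claim} this cobordism has order at most $q-1$, and $\pm h$ are regular
values, because $(q-1)c/q < h$. Thus
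$$ P(h,h+\delta) \sim_{q-1} P(-h,h+\delta). $$

\smallskip
\noindent\textbf{Step 2.}
Now let $c$ decrease from $h+\delta$ to $-h+\delta$. For $c \neq 0$,
\eqref{claim} shows that $P(-h,c)$ is a level of order at most $q-1$. These
levels vary smoothly with $c$, except at $c=0$.

Near the new divisor, they are the reduced spaces for the semifree action of
$\sigma$ on $\big(U \cap H\inv(-h)\big) \times \C$. The fixed set of this action
is
$$ Y = \big(\nu^- \cap H\inv(-h)\big) \times \{0\}. $$
It is compact, because $\mu = h$ on it. By Lemma~\ref{local structure}, the
family is smooth away from $Y$ even at $c=0$. The weight $-1$ of $\sigma$ occurs
on $\C$. The weight $+1$ occurs on each component of $Y$ by \eqref{table},
because $K$ has a positive weight at every point of $Z^K$. By Lemma~\ref{flip},
the levels on the two sides of $c=0$ have deformation equivalent blow-ups. (If
$Y$ is empty, they are themselves deformation equivalent.) Thus
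\[ P(-h,h+\delta) \sim_{q-1} P(-h,-h+\delta). \qedhere \]
\end{proof}

\begin{Example}
Consider a fixed point with weights $(2,1,-1,-1)$, so that $q=2$. The reduced
space above it has an isolated singular point of order two, which $R_2$ replaces
by a copy of $\CP^2$. Step~1 crosses a fixed point with weights $(1,1,-1,-1)$,
and Step~2 blows down a ruled surface. This is the familiar factorization of
Francia's flip.
\end{Example}

\section{Blowing up}
\label{sec:blowing}

Step~2 above introduces blow-ups of levels on which the action is not free. To
close the induction we must therefore treat the move (B) as well. We do so by
turning the surgery $R_q$ into a cobordism and blowing up that cobordism.

\begin{Proposition} \label{blowing}
Let $q \geq 2$, and let $C$ be a center in a level $P$ of order at most $q$.
Then $R_q(\Bl_C P) \sim_{q-1} R_qP$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{choices}, we may assume that there is a rotation $\rho$ of type
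$q$ about $Z = P^{\Z_q}$ that preserves $C$. Form a thickening $P \times I$,
using a connection one-form that is $\rho$-invariant near $Z$. If $I$ is small
enough, $C \times I$ is a center, and $\rho$ is a rotation of type $q$ about
$Z \times I$ that preserves it. Let $\mu$ be the moment map of $\rho$ on the
thickening. The circle $\sigma$ of \eqref{sigma} acts freely near $Z \times I$,
with moment map $(H+\mu)/q$.

Let $\widehat W$ be the cut of $P \times I$ by $\sigma$ at $H + \mu \geq 0$, and
let $\widehat C \subset \widehat W$ be the cut of $C \times I$; it is a center.
Fix a small $h>0$. Up to deformation, the level $H=h$ of $\widehat W$ is $P$,
and it meets $\widehat C$ in $C$. The level $H=-h$ is $R_qP$, and it meets
$\widehat C$ in a center $C'$, which may be empty.

By the proof of Lemma~\ref{order drops}, the points of the new divisor with
$\mu > 0$ have stabilizers of order less than $q$. The remaining points of the
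new divisor come from $Z \times \{0\}$, and they are fixed. Their weights are
computed by letting $K(t)\sigma(t^{-q})$ act in \eqref{cut}. This circle acts on
the first factor as $\rho\inv$, and on $\C$ with weight $q$. So the non-zero
weights are $q$, on $\C$, and $a-q$, on $\nu_a$. Hence $\widehat W$ is a
cobordism of order at most $q$.

At a fixed point in $\widehat C$, the factor $\C$ is tangent to $\widehat C$.
Therefore
\begin{equation} \label{normal weights}
\text{all the weights on the normal bundle of $\widehat C$ lie in $[1-q,0]$.}
\end{equation}
Over a slightly smaller interval, let $\widetilde W$ be a blow-up of
$\widehat W$ along $\widehat C$ whose size is much smaller than $h$. We claim
that it is a cobordism of order at most $q$.

Consider a line in the normal space of $\widehat C$ at a point $x$. If $x$ is
not fixed, the stabilizer of the line is contained in that of $x$. If $x$ is
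fixed and the line is not, then the order of the stabilizer divides a non-zero
difference of two normal weights, so it is less than $q$ by
\eqref{normal weights}. If the line is fixed, we use \eqref{blowup weights}. The
positive weight $q$ is one of the $\gamma_i$. Either $\beta_1 < 0$, or
$\beta_1 = 0$ and the weights are the same as at $x$. In both cases there is a
negative weight. This proves the claim.

The levels $H=h$ and $H=-h$ of $\widetilde W$ are $\Bl_C P$ and
$\Bl_{C'}(R_qP)$. The second of these has order at most $q-1$, so $R_q$ does not
change it. By Proposition~\ref{crossing} and the move (B),
\[ R_q(\Bl_C P) \ \sim_{q-1} \ \Bl_{C'}(R_qP) \ \sim_{q-1} \ R_qP. \qedhere \]
\end{proof}

\section{Proof of the factorization theorem}
\label{sec:proof factorization}

We can now complete the induction. The \textbf{resolution} of a level $P$ of
order at most $q$ is the compact symplectic $G$-manifold
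$$ R(P) = (R_2R_3 \cdots R_qP)/K . $$
By Lemma~\ref{order drops}, its deformation class depends only on that of $P$,
and not on $q$. If $P$ has order one, then $R(P) = P/K$. In general, we can
arrange that $R(P)$ agrees with $P/K$ outside any given neighbourhood of the
non-free orbits.

\begin{refTheorem} \label{orbifold version}
The resolutions of any two regular levels of a cobordism are $G$-equivariantly
birational.
\end{refTheorem}

\begin{proof}
Let $P$ and $P'$ be the two levels. Over a relatively compact interval the
cobordism has finite order, so $P \sim_q P'$ for some $q$. If $q \geq 2$, apply
Lemma~\ref{order drops}, Proposition~\ref{crossing} or
Proposition~\ref{blowing} to each move in a chain from $P$ to $P'$. This gives
$R_qP \sim_{q-1} R_qP'$. By descending induction,
$$ R_2 \cdots R_qP \ \sim_1 \ R_2 \cdots R_qP'. $$

Now divide by $K$. For levels of order one, the moves (D) and (B) induce
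deformations and blow-ups of the quotients. A cobordism of order one is
semifree, so its reduced spaces are equivariantly birational by
Lemma~\ref{flip}, applied with $\sigma = K$ at each critical value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factorization}]
The action is faithful, and $h$ and $h'$ are regular values that lie in the
interior $I$ of the interval $H(W)$. Because $W$ is connected and $H$ is proper,
every local extremum of $H$ is a global extremum; see \cite{LMTW} and
\cite[\S 2]{KT3}. So $H\inv(I)$ is a cobordism, and
Theorem~\ref{orbifold version} applies.
\end{proof}

\begin{Remark}
Cuts and quotients inherit moment maps, and the deformations in
Lemma~\ref{choices} add the differential of an invariant one-form. So if the
action of $G$ on $W$ is Hamiltonian, then so is its action on every manifold in
the factorization.
\end{Remark}

\section*{Part II: Classification}

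\section{Vertex components}
\label{sec:vertex}

In this section we show that the equivariant birational class of a Hamiltonian
$T$-manifold is determined by a neighbourhood of one vertex component.

Let $M$ be a Hamiltonian $T$-manifold, and let $\xi \neq 0$ be an integral
element of $\ft$. Let $K$ act on $M \times \C$, through $\xi$ on $M$ and with
weight one on $\C$, and let $G=T$ act on the first factor. The moment map for
$K$ is
$$ H_\xi(x,w) = \langle \Phi(x),\xi \rangle + |w|^2 . $$

\begin{Lemma} \label{resolved cut}
For every regular value $c$ in the image of $H_\xi$, the resolution of
$H_\xi\inv(c)$ is $T$-equivariantly birational to $M$.
\end{Lemma}

\begin{proof}
The complement of the minimum of $H_\xi$ is a cobordism. Indeed, the weight $1$
occurs at each fixed point, and a negative weight occurs unless the point is a
local minimum, hence a global minimum, of $\langle \Phi,\xi \rangle$. For large
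$c$, the circle $K$ acts freely on $H_\xi\inv(c)$, and the quotient is $M$ with
its symplectic form and its $T$-action. Now apply
Theorem~\ref{orbifold version}.
\end{proof}

\begin{Proposition} \label{germ}
Let $F \subset M$ and $F' \subset M'$ be vertex components of Hamiltonian
$T$-manifolds. If some symplectomorphism $F \to F'$ lifts to an equivariant
isomorphism of symplectic normal bundles, then $M$ and $M'$ are equivariantly
birational.
\end{Proposition}

\begin{proof}
By the equivariant symplectic neighbourhood theorem, $F$ and $F'$ have
isomorphic neighbourhoods. Normalize the moment maps to vanish on $F$ and $F'$,
and choose an integral $\xi$ that is positive on all the normal weights. Then
$F \times \{0\}$ and $F' \times \{0\}$ are the minima of the two functions
$H_\xi$. For small $c>0$, the levels $H_\xi\inv(c)$ in $M \times \C$ and
$M' \times \C$ are therefore isomorphic. By Lemma~\ref{resolved cut}, their
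common resolution is equivariantly birational both to $M$ and to $M'$.
\end{proof}

\section{Projective bundles}
\label{sec:bundles}

The purpose of this section is to show that projective bundles are birationally
trivial.

Let $F$ be a compact connected symplectic manifold, and let $E \to F$ be a
complex vector bundle on which $T$ acts fiberwise. An invariant unitary
connection on $E$ determines a closed invariant two-form $\eta$ on $\PP(E)$
that is positive on the fibers, namely the curvature form of $\cO(1)$. For small
$\eps>0$, the form $\omega_F + \eps\eta$ is symplectic, and the action is
Hamiltonian. The deformation class of this form depends only on $E$ and on the
deformation class of $\omega_F$. It does not change if $E$ is tensored with a
line bundle. We always equip $\PP(E)$ with such a form.

\begin{Proposition} \label{trivial bundle}
The manifold $\PP(E)$ is equivariantly birational to $F \times \PP(E_x)$, where
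$E_x$ is a fiber of $E$.
\end{Proposition}

For a center $Z \subset F$, let $p \colon \Bl_Z F \to F$ be the continuous map
that projects the new divisor to $Z$ and stretches a collar radially.

\begin{Lemma} \label{pullback}
The manifold $\PP(p^*E)$ is deformation equivalent to the blow-up of $\PP(E)$
along $\PP(E|_Z)$.
\end{Lemma}

\begin{proof}
Choose an ordinary rotation about $Z$, and a tubular projection that is
invariant under it. Near $Z$, identify $E$ with the pullback of $E|_Z$, and use
a pulled back connection. The rotation then lifts to $\PP(E)$, and $\eta$ is
basic for the lift. So the lift is an ordinary rotation about $\PP(E|_Z)$, whose
moment map is pulled back from $F$. The resulting cut is $\PP(p^*E)$ with the
form $\omega_{\Bl_Z F} + \eps\eta$.
\end{proof}

We will use the following result of Donaldson \cite{Do} and Auroux \cite{Au}.

\begin{refTheorem} \label{DA}
Let $(F,\omega_F)$ be a compact symplectic manifold, let $\mathcal L$ be a line
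bundle whose first Chern class is represented by $\omega_F$, and let $V$ be a
complex vector bundle over $F$. For all large $n$, the bundle
$V \otimes \mathcal L^n$ has a section that is transverse to zero and whose zero
set $Z$ is symplectic. Along $Z$ the derivative of the section is homotopic,
through real isomorphisms from the normal bundle $\nu_Z$ to
$(V \otimes \mathcal L^n)|_Z$, to one that is complex linear for a compatible
complex structure on $\nu_Z$.
\end{refTheorem}

The last assertion holds because the sections in \cite{Au} are asymptotically
holomorphic and uniformly transverse to zero. Every symplectic form can be
deformed to an integral one, so the theorem applies to any $F$ after a
deformation.

\begin{proof}[Proof of Proposition~\ref{trivial bundle}]
We first reduce to the case that $E$ is a sum of line bundles. Let $V$ be a
weight subbundle of $E$, and take a section as in Theorem~\ref{DA}. Using the
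homotopy of its derivative, we can change the section, without changing its
zeros, so that on a tube around $Z$ it is the tautological section of the
pullback of $\nu_Z \cong (V \otimes \mathcal L^n)|_Z$. The line that it spans is
then constant along the circles that are collapsed in the blow-up. Hence
$p^*(V \otimes \mathcal L^n)$, and so also $p^*V$, has a line subbundle.

Repeat this with a complement of the line subbundle, and then with the other
weight subbundles. After finitely many deformations and blow-ups of $F$, the
pullback of $E$ is an equivariant sum of line bundles. By Lemma~\ref{pullback},
these steps change neither the birational class of $\PP(E)$ nor that of
$F \times \PP(E_x)$.

After tensoring with a line bundle, we may thus assume that
$$ E = \C \oplus L_1 \oplus \dots \oplus L_r , $$
with a direct sum connection. It is enough to prove the claim for the torus
$(S^1)^r$ that rotates the $L_i$, because $T$ acts through it. For this torus,
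the section $\PP(\C) \cong F$ is a vertex component, with normal bundle
$\bigoplus L_i$.

Let $D \subset F$ be a symplectic submanifold of codimension two, and let $E'$
be obtained from $E$ by replacing $L_1$ with $L_1 \otimes \cO(-D)$. Blow up
$\PP(E)$ along the center
$$ \PP(\C \oplus L_2 \oplus \dots \oplus L_r)\big|_D . $$
An ordinary rotation about this center preserves $F$, and it restricts to an
ordinary rotation about $D$. It acts with weight one on $L_1|_D$ and trivially
on the other $L_i|_D$. In \eqref{cut}, the line bundle of weight $-1$ has the
section $w$, which vanishes along the new divisor. So the blow-up has the vertex
component $\Bl_D F$, with normal bundle
$$ p^*\big( (L_1 \otimes \cO(-D)) \oplus L_2 \oplus \dots \oplus L_r \big). $$
By Proposition~\ref{germ}, the blow-up is equivariantly birational to
$\PP(p^*E')$. By Lemma~\ref{pullback}, it follows that $\PP(E)$ and $\PP(E')$
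are equivariantly birational.

Finally, apply Theorem~\ref{DA} to $L_1$ and to the trivial line bundle, with
the same $n$. This gives $L_1 \cong \cO(D_1) \otimes \cO(-D_2)$ for symplectic
submanifolds $D_1$ and $D_2$ of codimension two. By the previous paragraph, we
may replace $L_1$ by $\cO(-D_2)$, and then by the trivial bundle. Do the same
for the other $L_i$.
\end{proof}

\section{Proof of the classification theorems}
\label{sec:proof}

It remains to prove the first two theorems of Section~\ref{sec:intro}.

\begin{proof}[Proof of Theorem~\ref{thm:ruled}]
Let $N$ be the normal bundle of $F$. Then $F$ is also a vertex component of
$\PP(N \oplus \C)$, with the same symplectic form and the same normal bundle.
The theorem follows from Propositions~\ref{germ} and~\ref{trivial bundle}.
\end{proof}

For Theorem~\ref{thm:classification} we need two more lemmas. Given
$\alpha = (\alpha_1,\dots,\alpha_r) \in (\ell^*)^r$, let $X(\alpha)$ be
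$(S^2)^r$, with $T$ rotating the $i$th factor by the weight $\alpha_i$.

\begin{Lemma} \label{change weights}
For every $A \in \GL_r(\Z)$, the manifolds $X(\alpha)$ and $X(A\alpha)$ are
equivariantly birational. They are also equivariantly birational to $\CP^r$
with weights $0,\alpha_1,\dots,\alpha_r$.
\end{Lemma}

\begin{proof}
These actions are pulled back along a homomorphism $T \to (S^1)^r$. So we may
assume that $T = (S^1)^r$ and that $\alpha$ is a basis of $\ell^*$. The second
claim then follows from Proposition~\ref{germ}.

Permuting the $\alpha_i$ or changing their signs gives a deformation equivalent
manifold. By \eqref{blowup weights}, the blow-up of $X(\alpha)$ along
$\{0\} \times \{0\} \times (S^2)^{r-2}$ has a fixed point with weights
$\alpha_1, \alpha_2 - \alpha_1, \alpha_3, \dots, \alpha_r$. By
Proposition~\ref{germ}, we may therefore replace $\alpha_2$ by
$\alpha_2 - \alpha_1$. These operations generate $\GL_r(\Z)$.
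\end{proof}

Fix $\xi \in \ft$ that pairs non-trivially with every non-zero element of
$\ell^*$. For a symplectic $T$-action, call a component of the fixed point set a
\textbf{source} if all its normal weights are positive on $\xi$. A Hamiltonian
$T$-manifold has exactly one source, the minimum of $\langle \Phi,\xi \rangle$.

\begin{Lemma} \label{source}
Let $M$ and $M'$ be equivariantly birational Hamiltonian $T$-manifolds of
complexity $k$, with sources $F$ and $F'$ of dimensions $2f$ and $2f'$. Then
$F \times (S^2)^{k-f}$ and $F' \times (S^2)^{k-f'}$ are birational.
\end{Lemma}

\begin{proof}
We follow the source through a chain from $M$ to $M'$. The action remains
faithful along the chain, so every fixed component has dimension at most $2k$.
A deformation of the manifold induces a deformation of each source.

Consider a blow-up along a center $C$, with normal bundle $\nu$. The fixed
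components of the blow-up are of two kinds. First, each fixed component $F$ that
is not contained in $C$ gives $\Bl_{F \cap C}F$, which has the same weights as
$F$. Second, there are the bundles $\PP(\nu^\beta)$ over the components of
$C^T$, where $\nu^\beta$ is the subbundle of a non-zero weight $\beta$. By
\eqref{blowup weights}, such a bundle is a source exactly if it lies over a
source $F \subset C$ and $\beta$ is the weight of $\nu|_F$ with the smallest
value on $\xi$.

So the sources before and after the blow-up correspond bijectively, and $F$ is
replaced either by a blow-up of $F$ or by a projective bundle over $F$. In the
second case, the neighbourhood theorem for $F$ shows that the form is of the
kind considered in Section~\ref{sec:bundles}. By
Proposition~\ref{trivial bundle} and Lemma~\ref{change weights}, the bundle is
birational to the product of $F$ with a power of $S^2$. In both cases the
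birational class of $F \times (S^2)^{k-f}$ is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
Taking the product with a fixed symplectic manifold preserves equivariant
birational equivalence. Let $F$ be any vertex component of $M$, of dimension
$2f$, with normal weights $\alpha = (\alpha_1,\dots,\alpha_r)$. By
Theorem~\ref{thm:ruled} and Lemma~\ref{change weights}, $M$ is equivariantly
birational to $F \times X(A\alpha)$ for every $A \in \GL_r(\Z)$.

The action is faithful, so the $\alpha_i$ generate $\ell^*$. Hence we can choose
$A$ so that $A\alpha$ consists of the given basis of $\ell^*$ followed by
$r - d = k - f$ zeros. This proves (1), with $B = F \times (S^2)^{k-f}$, and so
it also proves the first claim of (3).

The source of $B \times (S^2)^d$ is a copy of $B$. So (2) follows from (1) and
Lemma~\ref{source}.

Finally, suppose that $T$ acts freely on a non-empty fiber $\Phi\inv(\alpha)$.
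Then it acts freely on the preimage $V$ of a small closed ball around $\alpha$,
and the reduced spaces over this ball are deformation equivalent. Let
$\xi_1,\dots,\xi_d$ be a basis of the integral lattice in $\ft$. Choose a
regular value $c_1$ of $H_{\xi_1}$ that is close to
$\langle \alpha,\xi_1 \rangle$. The quotient $H_{\xi_1}\inv(c_1)/K$ is the
orbifold cut of $M$ at $\langle \Phi,\xi_1 \rangle \leq c_1$, and $K$ acts
freely over $V$. So we can choose its resolution $M_1$ to contain the cut of
$V$ unchanged. By Lemma~\ref{resolved cut}, $M_1$ is a Hamiltonian $T$-manifold
that is equivariantly birational to $M$.

The circle generated by $\xi_2$ acts freely on the cut of $V$, so we can repeat
this step with $M_1$ and $\xi_2$, and so on. After $d$ steps we obtain a
Hamiltonian $T$-manifold $M_d$ that is equivariantly birational to $M$. It has a
fixed component $\Phi\inv(\alpha')/T$, for some $\alpha'$ close to $\alpha$,
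whose normal weights are the negatives of the basis dual to the $\xi_i$. This is
a vertex component of dimension $2k$. The second claim of (3) now follows from
the first claim, applied to $M_d$.
\end{proof}

\end{document}
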